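\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{assump}[thm]{Assumption}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}
\renewcommand{\labelenumi}{(\roman{enumi})}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\spp}{sp}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\U}{\mathfrak{U}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\red}{\mathrm{red}}

\title{Rational varieties with no liftable finite cover}
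\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
 Consider a proper flat family of relative dimension at least three over a discrete valuation
 ring of mixed characteristic. We prove that a Cartier divisor in the special fiber which can be
 contracted to a point deforms set-theoretically, whatever the singularities of the fiber.
 As an application, we construct in every characteristic $p>0$ a smooth projective rational
 threefold of which no finite cover, not even a non-reduced one, lifts to characteristic $0$.
 In particular, it does not lift up to universal homeomorphism.
\end{abstract}

\section{Introduction}\label{sec:intro}
Let $k$ be an algebraically closed field of characteristic $p>0$. We say that a proper
$k$-scheme \emph{lifts} if, after enlarging $k$, it is the special fiber of a proper flat scheme
over a complete discrete valuation ring of characteristic $0$.
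The first smooth projective variety that does not lift was found by Serre \cite{Ser}.
It has a finite cover that lifts, which raised the question of whether non-liftability can
always be removed by passing to a cover. Van Dobben de Bruyn \cite{vDdB} gave a negative answer
for \emph{smooth} covers; the case of smooth purely inseparable covers is due to Deligne (see the
introduction of \cite{vDdB}). The obstruction in \cite{vDdB} comes from morphisms to curves of
higher genus, and so requires a large fundamental group.

There are also simply connected varieties that do not lift. Liedtke and Satriano \cite{LS} and
Achinger and Zdanowicz \cite{AZ} constructed rational ones, and Hu and Zhang \cite{HZ} recently
found one whose $\ell$-adic cohomology ring has no $\Q$-form. These results are about the variety
$X$ itself. They do not exclude that a singular finite cover of $X$ lifts, or even a nilpotent
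thickening, which has the same \'etale site as $X$. Such lifts are much harder to control.
The generic fiber of a lift of a multiple hyperplane is an arbitrary hypersurface, so its
cohomology may be far larger than that of $X$. Moreover, the deformation theory of the special
fiber is unknown, and there is no a priori reason for line bundles or subvarieties to lift
along with it.

In this paper we show that there are rational varieties for which none of these lifts exists.
The proof rests on the following stability theorem, in which nothing is assumed about the
singularities of either fiber.

\begin{thm}[Theorem \ref{thm:stability}]\label{thm:intro-stability}
 Let $\OO$ be a complete discrete valuation ring of characteristic $0$ with residue field $k$,
 and $\Y$ a proper flat $\OO$-scheme whose special fiber $Y$ has pure dimension $n\ge 3$.
 Let $W\subset Y$ be a closed subset with the following properties:
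 \begin{itemize}
  \item $W$ is the support of an effective Cartier divisor on $Y_\red$;
  \item $W$ is a fiber of a morphism $Y_\red\to\PP^N$ whose other fibers are finite.
 \end{itemize}
 Then, after a finite extension of $\OO$, there is an $\OO$-flat closed subscheme of $\Y$
 whose special fiber has support $W$.
\end{thm}

The stability of exceptional divisors in complex manifolds goes back to Kodaira \cite{Kod}.
The earlier result closest to Theorem \ref{thm:intro-stability} is that of Koll\'ar
\cite[Propositions 22 and 24]{Kol}, who treats singular exceptional divisors in families over
a complex disc. Our argument takes place on the rigid analytic tube of $W$. We show that this
tube is proper over an open polydisc and has only finitely many positive-dimensional fibers.
By Artin vanishing, its cohomology in degrees greater than $n$ is detected on these fibers.
On the other hand, the trace map shows that certain classes of degree $2n-2$ on $W$ remain
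non-zero on the tube. Hence some of the fibers are divisors.

Our main application is the following.

\begin{thm}[Theorem \ref{thm:main}, Corollary \ref{cor:homeo}]\label{thm:intro-main}
 Every smooth projective variety of dimension at least $3$ over $k$ can be transformed, by
 blow-ups along smooth centers, into a variety $X$ with the following properties.
 \begin{enumerate}
  \item No scheme admitting a finite surjective morphism to $X$ lifts.
  \item No proper $k$-scheme with the same perfection as $X$ lifts.
  \item For any embedding $X\subset\PP^N$, no positive multiple of $[X]$ is the specialization
        of an effective cycle in characteristic $0$.
 \end{enumerate}
 In particular, there is a smooth projective rational threefold with these properties.
\end{thm}

For rational varieties the dimension is optimal, since every smooth projective rational surface
lifts. For projective lifts we can go beyond finite covers: Theorem \ref{thm:main} (ii) excludes
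every cover $Y\to X$ whose components dominate $X$ and whose fibers have codimension at least $3$
in $Y$, for instance every flat cover. We do not decide whether $X$ has a liftable cover outside
these classes, and we do not treat formal lifts that are not algebraizable.

The paper is organized as follows. Section \ref{sec:tube} studies the tube of a contractible
subset, and Section \ref{sec:stability} deduces Theorem \ref{thm:intro-stability}.
In Section \ref{sec:surface} we prepare a surface $S$, in the spirit of \cite{vDdB}, onto which
no special fiber can map. In Section \ref{sec:covers} we construct $X$ so that it contains a
contractible divisor dominating $S$, and prove Theorem \ref{thm:intro-main}.
Appendix \ref{sec:forms} proves a lemma on one-forms needed in Section \ref{sec:surface}.

\section{The tube of a contractible subset}\label{sec:tube}
Let $\OO$ be a complete discrete valuation ring with residue field $k$, uniformizer $\varpi$ and
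fraction field $K$ of characteristic $0$. We write $\overline{K}$ for an algebraic closure of $K$
and $\C_K$ for its completion. The special fiber of an $\OO$-scheme is indicated by a
subscript $s$. For a prime $\ell\neq p$ we put $\Lambda=\Z/\ell\Z$, and we omit Tate twists.

Let $\Y$ be a proper flat $\OO$-scheme such that $Y=\Y_s$ has pure dimension $n$,
and let $W$ be a closed subset of $Y$.

\begin{assump}\label{assump:contr}
 There are a $k$-morphism $g\colon Y_\red\to\PP^N$ and a closed point $o\in\PP^N$ such that
 $W=g^{-1}(o)$ and $g$ is finite over $\PP^N\setminus\{o\}$.
\end{assump}

We denote by $R\Psi$ the nearby cycle functor of $\Y$. This section is devoted to the following
statement.

\begin{prop}\label{prop:vanishing}
 Under Assumption \ref{assump:contr}, after a finite extension of $\OO$, there is a closed
 subscheme $\mathcal{F}\subset\Y$ with $\mathcal{F}_s\subset W$ set-theoretically such that
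 \[
  H^i(W,R\Psi j_!\Lambda)=0\quad\text{for all $i>n$ and all $\ell\neq p$},
 \]
 where $j$ is the inclusion of $\Y_K\setminus\mathcal{F}_K$ into $\Y_K$.
\end{prop}

A high power $Y\to Y^{(q)}$ of the relative Frobenius factors through $(Y_\red)^{(q)}$.
Composing it with $g^{(q)}$, we may assume that $g$ is defined on $Y$. Let $h\colon Y\to Y'$ be
the first map in its Stein factorization. Then $h(W)$ is finite, $W=h^{-1}(h(W))$, and $h$ is an
isomorphism outside $W$. Let $R$ be the completion of $\OO_{Y'}$ along $h(W)$. It is a complete
semi-local $k$-algebra, whose radical we denote by $\m$. Put $Y_R=Y\times_{Y'}\Spec R$.

Let $\U$ be the formal completion of $\Y$ along $W$. Its reduction $\U_0$ modulo $\varpi$ is the
$\m$-adic completion of $Y_R$. By the theorem on formal functions,
\begin{equation}\label{eq:formal}
 H^0(\U_0,\OO_{\U_0})=R,\qquad \dim_k H^1(\U_0,\OO_{\U_0})<\infty .
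\end{equation}
The next two lemmas extend the contraction to $\U$. They are a formal counterpart of the
contraction of relatively exceptional sets in complex geometry \cite{KS}.

\begin{lem}\label{lem:functions}
 The image $R'$ of $H^0(\U,\OO_\U)\to R$ contains $\m^e$ for some $e\ge 1$.
\end{lem}

\begin{proof}
 Let $C^\bullet$ be the \v{C}ech complex of $\OO_\U$ for a finite affine covering. Its terms are
 $\varpi$-adically complete and torsion free, and $C^\bullet/\varpi$ computes the cohomology of
 $\OO_{\U_0}$. Put $M=H^1(C^\bullet)$. The long exact sequence gives $R/R'\cong M[\varpi]$ and an
 injection of $M/\varpi M$ into $H^1(\U_0,\OO_{\U_0})$. By \eqref{eq:formal}, finitely many
 cocycles $z_1,\ldots,z_t$ generate $M/\varpi M$. Any cocycle can thus be written as
 $\sum a_iz_i+db+\varpi z'$ with $a_i\in\OO$, $b\in C^0$ and a cocycle $z'$. Repeating this with
 $z'$ and using completeness, we see that the $z_i$ generate $M$ over $\OO$.
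 Hence $R/R'$ is finite-dimensional over $k$.

 The kernel of $R'\to\End_k(R/R')$ is $\{x\in R'\mid xR\subset R'\}$. It is an ideal of $R$ of
 finite codimension, and therefore contains a power of $\m$.
\end{proof}

Choose $\bar x_1,\ldots,\bar x_r\in\m^e$ spanning $\m^e/\m^{2e}$ over $k$, and lift them to
$x_1,\ldots,x_r\in H^0(\U,\OO_\U)$. The monomials of degree $a$ in the $\bar x_i$ span
$\m^{ea}/\m^{e(a+1)}$. Consequently the map $k[[X]]=k[[X_1,\ldots,X_r]]\to R$ given by
$X_i\mapsto\bar x_i$ has image $k+\m^e$. It is finite, and becomes surjective after inverting
any $X_i$. It follows that
\begin{equation}\label{eq:immersion}
 \parbox{0.8\textwidth}{$Y_R\to\Spec k[[X]]$ is proper, and is a closed immersion over the
 complement of the closed point.}
\end{equation}
As $(\varpi,x_1,\ldots,x_r)$ is an ideal of definition of $\U$, the $x_i$ define a proper adic
morphism $\U\to\Spf\OO[[X]]$. Passing to generic fibers, we get a morphism of rigid spaces
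\[
 \phi\colon T\to\BB,
\]
where $T\subset\Y_K^{\mathrm{an}}$ is the tube of $W$ and $\BB$ is the open unit polydisc of
dimension $r$. Over a closed polydisc in $\BB$, it is the generic fiber of a proper morphism of
$\varpi$-adic formal schemes. Hence $\phi$ is proper by \cite[Theorem 3.1]{Lut}.

\begin{lem}\label{lem:fibers}
 There is a finite set $\Sigma$ of classical points of $\BB$ such that $\phi$ is a monomorphism
 over $\BB\setminus\Sigma$.
\end{lem}

\begin{proof}
 Let $\mathcal{I}$ be the ideal of the diagonal in $\U\times_{\Spf\OO[[X]]}\U$. Since $\U$ is flat
 over $\OO$, the quotient $\mathcal{I}/\varpi\mathcal{I}$ is the ideal of the diagonal of $\U_0$.
 This is the completion of the ideal of the diagonal of $Y_R$ over $k[[X]]$, which by
 \eqref{eq:immersion} is killed by a power of $(X_1,\ldots,X_r)$. Thus
 $X_i^t\mathcal{I}\subset\varpi\mathcal{I}$ for some $t$ and all $i$.

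 Let $\mathcal{J}$ be the quotient of $\mathcal{I}$ by its $\varpi$-power torsion, and put
 $L=\End(\mathcal{J})$. By \cite[Th\'eor\`eme 3.4.2]{EGA}, $L$ is a finite $\OO[[X]]$-module.
 As $\mathcal{J}$ is torsion free, the endomorphism $X_i^t$ lies in $\varpi L$. So $L/\varpi L$ is
 finite-dimensional over $k$, and $L$, being $\varpi$-adically separated, is finite over $\OO$.
 Therefore $P_i(X_i)\mathcal{J}=0$ for some monic polynomials $P_i$ over $\OO$. Let $\Sigma$ be the
 common zero set of $P_1(X_1),\ldots,P_r(X_r)$ in $\BB$. Over its complement, the diagonal of
 $\phi$ is an isomorphism.
\end{proof}

We now recall the two results on \'etale cohomology that we need.
\begin{itemize}
 \item (Berkovich, \cite[Theorem 3.1, Corollary 3.5]{Ber}) For a constructible $\Lambda$-sheaf
       $\mathcal{G}$ on $\Y_K$, we have
       $H^i(W,R\Psi\mathcal{G})\cong H^i(T_{\C_K},\mathcal{G}^{\mathrm{an}})$.
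 \item (Hansen, \cite[Theorem 1.3]{Han}) For a Zariski-constructible $\Lambda$-sheaf
       $\mathcal{G}$ on a $K$-affinoid space $M$, the groups $H^i(M_{\C_K},\mathcal{G})$ are finite,
       and vanish for $i>\dim M$.
\end{itemize}

\begin{proof}[Proof of Proposition \ref{prop:vanishing}]
 Extend $\OO$ so that all points of $\Sigma$ are $K$-rational. Consider the closed formal
 subscheme of $\U$ defined by the ideal $\prod_{b\in\Sigma}(x_1-b_1,\ldots,x_r-b_r)$.
 On it, each $x_i$ is nilpotent modulo $\varpi$. Hence it is a closed formal subscheme of the
 $\varpi$-adic completion of $\Y$. By Grothendieck's existence theorem, it comes from a closed
 subscheme $\mathcal{F}\subset\Y$. We have $\mathcal{F}_s\subset W$ and
 $\mathcal{F}_K^{\mathrm{an}}=\phi^{-1}(\Sigma)$ as sets.

 Exhaust $\BB$ by closed polydiscs $\BB_a$ $(a\ge 1)$ of increasing radii, and put
 $T_a=\phi^{-1}(\BB_a)$. As $\phi$ is proper, the image $M_a$ of $T_a$ is a closed analytic
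 subspace of $\BB_a$. It is an affinoid of dimension at most $n$. Let $j'$ be the inclusion of
 $M_a\setminus\Sigma$ into $M_a$, so that $j_!\Lambda=\phi^*j'_!\Lambda$ on $T_a$.
 By Lemma \ref{lem:fibers}, each geometric fiber of $\phi$ over $M_a\setminus\Sigma$ is a single
 point. Proper base change therefore gives $j'_!\Lambda\cong R\phi_*j_!\Lambda$ on $M_a$, whence
 \[
  H^i(T_{a,\C_K},j_!\Lambda)\cong H^i(M_{a,\C_K},j'_!\Lambda).
 \]
 These groups are finite, so their projective limit over $a$ is $H^i(T_{\C_K},j_!\Lambda)$.
 They vanish for $i>n$, and Berkovich's isomorphism finishes the proof.
\end{proof}

\section{Stability of contractible divisors}\label{sec:stability}
We keep the notation of Section \ref{sec:tube}. Suppose in addition that $W$ is the support of an
effective Cartier divisor $\Delta$ on $Y_\red$. Let $[Y]=\sum_a\mu_a[Y_a]$ be the fundamental cycle
of $Y$, and define the $(n-1)$-cycle
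\[
 [\Delta]=\sum_a\mu_a[\Delta|_{Y_a}]=\sum_i m_i[W_i].
\]
Here $W_i$ runs through the irreducible components of $W$, and every $m_i$ is positive.
We prove Theorem \ref{thm:intro-stability} in the following more precise form.

\begin{thm}\label{thm:stability}
 Suppose that Assumption \ref{assump:contr} holds and that $n\ge 3$. After a finite extension of
 $\OO$, there are finitely many integral closed subschemes $\D_j\subset\Y$, flat of relative
 dimension $n-1$ over $\OO$ and with $\D_{j,s}\subset W$ set-theoretically, such that $[\Delta]$ is
 a $\Q$-linear combination of the cycles $[\D_{j,s}]$. In particular, $W=\bigcup_j\D_{j,s}$.
\end{thm}

For a proper scheme $Z$ of dimension at most $d$ over an algebraically closed field,
$H^{2d}(Z,\Lambda)$ is the direct sum of one copy of $\Lambda$ for each $d$-dimensional
irreducible component. The trace map $\Tr_Z\colon H^{2d}(Z,\Lambda)\to\Lambda$ is the sum of the
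traces of the reduced components, weighted by their multiplicities. If $\mathcal{V}$ is proper and
flat of relative dimension $d$ over $\OO$, the specialization map
$\spp\colon H^{2d}(\mathcal{V}_s,\Lambda)\to H^{2d}(\mathcal{V}_{\overline K},\Lambda)$ satisfies
\begin{equation}\label{eq:trace}
 \Tr_{\mathcal{V}_{\overline K}}\circ\spp=\Tr_{\mathcal{V}_s},
\end{equation}
because the relative trace commutes with base change \cite[Expos\'e XVIII, Th\'eor\`eme 2.9]{SGA4}.
The same holds with coefficients in $\Q_\ell$. As in Mieda \cite[\S 2]{Mie}, we use this identity to
show that classes on a non-reduced special fiber survive specialization.

The divisor $\Delta$ has a class $u\in H^2_W(Y,\Lambda)$, which we view as a morphism
$\Lambda_W\to\Lambda[2]$ in the derived category of $Y$. Tensoring with a complex $\mathcal{G}$,
we obtain maps
\[
 u\cup -\colon H^i(W,\mathcal{G})\to H^{i+2}(Y,\mathcal{G}),
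\]
functorial in $\mathcal{G}$. For $c\in H^{2n-2}(W,\Lambda)$ we put $c_i=\Tr_{W_i}(c)$.
The map $c\mapsto(c_i)_i$ is an isomorphism onto $\bigoplus_i\Lambda$.

\begin{lem}\label{lem:pairing}
 We have $\Tr_Y(u\cup c)=\sum_i m_ic_i$.
\end{lem}

\begin{proof}
 Let $\nu\colon\widetilde Y_a\to Y_a$ be the normalization, and write
 $[\nu^*\Delta]=\sum_b n_b[\widetilde W_b]$. The class $\nu^*c$ has top degree on $\nu^{-1}(W)$.
 It therefore comes from a compactly supported class on a dense open subset along which both
 $\widetilde Y_a$ and $\nu^{-1}(W)_\red$ are smooth. The compatibility of the trace with the Gysin
 map of a smooth pair gives
 \[
  \Tr_{Y_a}(u\cup c)=\Tr_{\widetilde Y_a}(\nu^*u\cup\nu^*c)=\sum_b n_b\Tr_{\widetilde W_b}(\nu^*c).
 \]
 If $\widetilde W_b$ lies over $W_i$, then $\Tr_{\widetilde W_b}(\nu^*c)=[k(\widetilde W_b):k(W_i)]\,c_i$.
 Since $\nu_*[\nu^*\Delta]=[\Delta|_{Y_a}]$, the lemma follows by summing over $a$ with
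 weights $\mu_a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stability}]
 Take $\mathcal{F}$ as in Proposition \ref{prop:vanishing}. Since $\mathcal{F}_s\subset W$, we have
 $\dim\mathcal{F}_K\le n-1$. Extend $\OO$ so that the irreducible components of $\mathcal{F}_K$
 are geometrically irreducible. Let $\D_j$ be the reduced closures of those of dimension $n-1$,
 and write $[\D_{j,s}]=\sum_i a_{ji}[W_i]$. (We do not yet know that there are any.)
 The integers $a_{ji}$ do not depend on $\ell$.

 The hypothesis $n\ge 3$ means that $2n-2>n$. Proposition \ref{prop:vanishing} and the exact
 sequence $0\to j_!\Lambda\to\Lambda\to\Lambda_{\mathcal{F}_K}\to 0$ thus give an injection
 \[
  H^{2n-2}(W,R\Psi\Lambda)\hookrightarrow H^{2n-2}(W,R\Psi\Lambda_{\mathcal{F}_K})
  =H^{2n-2}(\mathcal{F}_{\overline K},\Lambda)=\bigoplus_j\Lambda .
 \]
 For $c\in H^{2n-2}(W,\Lambda)$, let $\tilde c$ be its image in $H^{2n-2}(W,R\Psi\Lambda)$.
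 By \eqref{eq:trace} for $\D_j$, the $j$th coordinate of $\tilde c$ is $\sum_i a_{ji}c_i$.

 Suppose that all these coordinates vanish. Then $\tilde c=0$, and so
 $\spp(u\cup c)=u\cup\tilde c$ is zero in $H^{2n}(Y,R\Psi\Lambda)=H^{2n}(\Y_{\overline K},\Lambda)$.
 By \eqref{eq:trace} for $\Y$ and Lemma \ref{lem:pairing}, we get $\sum_i m_ic_i=0$.

 This shows that the vector $(m_i)_i$ lies in the span of the vectors $(a_{ji})_i$ modulo every
 prime $\ell\neq p$. Hence it lies in their span over $\Q$. The last assertion follows because
 every $m_i$ is non-zero.
\end{proof}

\begin{exa}
 The theorem fails for $n=2$. A line $W$ on a smooth quartic surface $Y$ has self-intersection
 $-2$ and can be contracted. Lift $Y$ to a quartic whose coefficients are algebraically independent
 over $\Q$. By the Noether--Lefschetz theorem, every curve on the geometric generic fiber has
 positive self-intersection, so none of them specializes into $W$.
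\end{exa}

\section{An auxiliary surface}\label{sec:surface}
Let $A$ be a supersingular elliptic curve over $k$, and choose $a,b\in\End(A)$ with $ab\neq ba$.
Let $\psi_1,\ldots,\psi_5\colon A^2\to A$ be the homomorphisms sending $(x,y)$ to
\[
 x,\qquad y,\qquad x+y,\qquad x+ay,\qquad x+by.
\]
Fix a finite morphism $\pi\colon C\to A$ from a smooth projective curve of genus at least $2$.

\begin{defn}
 Let $S$ be a reduced irreducible component dominating $A^2$ of the scheme
 \[
  \{(z,c_1,\ldots,c_5)\in A^2\times C^5\mid \psi_i(z)=\pi(c_i)\text{ for all $i$}\}.
 \]
 It is a surface with a finite surjection $q\colon S\to A^2$ and morphisms $q_i\colon S\to C$
 satisfying $\pi\circ q_i=\psi_i\circ q$.
\end{defn}

\begin{prop}\label{prop:surface}
 If $\D$ is a proper flat $\OO$-scheme, there is no surjective $k$-morphism $\D_{s,\red}\to S$.
\end{prop}

\begin{rem}
 The combination of supersingular endomorphisms with morphisms to curves of higher genus is the
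 idea of \cite{vDdB}. We cannot quote the theorem proved there, as the schemes produced by
 Theorem \ref{thm:stability} are not smooth. Recording endomorphisms by their graphs is a device
 of Voisin \cite{Voi}.
\end{rem}

\begin{proof}[Proof of Proposition \ref{prop:surface}]
 Suppose that such a morphism exists. By passing to a component and applying Chow's lemma, we may
 assume that $\D$ is integral and projective, of relative dimension $d\ge 2$. Intersect $\D$ with
 $d-2$ hyperplanes over $\OO$ which cut $\D_s$ in dimension $2$. Every component of the
 intersection has dimension at least $3$, so the reduced intersection is flat over $\OO$.
 It meets every fiber of $\D_{s,\red}\to S$, as these have dimension at least $d-2$.
 Thus we may assume that $d=2$.

 Consider the ring homomorphism
 $H^*(S,\Q_\ell)\to H^*(\D_s,\Q_\ell)\to H^*(\D_{\overline K},\Q_\ell)$.
 The pull-back of the class of a point of $A^2$ has trace equal to a positive integer on $\D_s$.
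 By \eqref{eq:trace}, it is non-zero on a resolution $Z$ of some component of $\D_{\overline K}$.
 Descend $Z$ to a countable algebraically closed field, and embed this field and $\Q_\ell$ into
 $\C$. For a $k$-scheme, write $H^*(-)$ for $H^*(-,\Q_\ell)\otimes\C$. We have obtained a smooth
 complex projective surface $Z$ and a homomorphism of graded $\C$-algebras
 \[
  \rho\colon H^*(S)\to H^*(Z,\C)
 \]
 such that $\rho q^*$ is non-zero on $H^4(A^2)$.

 Put $H=H^1(A)$, $U=H^1(A^2)=H\oplus H$ and $U_i=\psi_i^*H$. Explicitly,
 \begin{gather*}
  U_1=H\oplus 0,\qquad U_2=0\oplus H,\qquad U_3=\{(h,h)\},\\
  U_4=\{(h,a^*h)\},\qquad U_5=\{(h,b^*h)\}.
 \end{gather*}
 We identify $H^1(Z,\C)$ with the space of harmonic one-forms. The wedge product of the images of a
 basis of $U$ has non-zero integral. Hence, for $z$ in a non-empty open subset of $Z$, evaluation
 at $z$ gives an isomorphism
 \[
  \mathrm{ev}_z\colon U\to\Omega^1_{Z,z}\oplus\overline{\Omega^1_{Z,z}},
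 \]
 where $\Omega^1_{Z,z}$ denotes the holomorphic cotangent space at $z$.

 The map $\rho q_i^*$ is non-zero on $H^2(C)=\pi^*H^2(A)$, because $\rho q^*$ is non-zero on
 $\bigwedge^2U_i$. By Poincar\'e duality on $C$, it is injective on $H^1(C)$. Choose a non-zero
 class in $H^1(C)$ orthogonal to the non-degenerate plane $\pi^*H$, and let $\beta_i$ be its image
 under $\rho q_i^*$. Every non-zero $\alpha\in\rho q^*U_i$ is linearly independent of $\beta_i$ and
 satisfies $\alpha\cup\beta_i=0$. Take $z$ as above at which no $\beta_i$ vanishes.
 By Lemma \ref{lem:forms}, there is a line $\lambda_i\subset\Omega^1_{Z,z}$, determined by
 $\beta_i(z)$, with $\mathrm{ev}_z(U_i)\subset\lambda_i\oplus\overline{\lambda_i}$.
 Both sides have dimension $2$, so they are equal.

 Let $J$ be the endomorphism of $U$ corresponding to $\sqrt{-1}$ on $\Omega^1_{Z,z}$ and
 $-\sqrt{-1}$ on its conjugate. Then $J$ preserves each $U_i$ and has two distinct eigenvalues
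 on it. From $U_1$, $U_2$ and $U_3$ we see that $J=J_0\oplus J_0$ for some $J_0\in\End(H)$.
 From $U_4$ and $U_5$ we see that $J_0$ commutes with $a^*$ and $b^*$. The centralizer of $J_0$ is
 commutative, so $a^*b^*=b^*a^*$. As $\End(A)$ acts faithfully on $H$, this contradicts
 $ab\neq ba$.
\end{proof}

\section{Non-liftability of covers}\label{sec:covers}
Here is the precise form of our main result.

\begin{thm}\label{thm:main}
 Let $V$ be a smooth projective variety of dimension $n\ge 3$ over $k$. There is a composite
 $X\to V$ of blow-ups along smooth centers with the following property.
 Let $k\hookrightarrow k'$ be an embedding into an algebraically closed field, $\Y$ a proper flat
 scheme over a complete discrete valuation ring of characteristic $0$ with residue field $k'$,
 and $Y$ its special fiber. Let $f\colon Y_\red\to X_{k'}$ be a surjective $k'$-morphism.
 \begin{enumerate}
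  \item The morphism $f$ is not finite.
  \item If $\Y$ is projective and every irreducible component of $Y$ dominates $X_{k'}$, then $f$ has
        a fiber of dimension at least $\dim Y-2$.
 \end{enumerate}
\end{thm}

We construct $X$ in two steps.

\begin{lem}\label{lem:divisor}
 There are a composite $V_1\to V$ of blow-ups along smooth centers and a smooth prime divisor
 $E_1\subset V_1$ admitting a surjective morphism to $S$.
\end{lem}

\begin{proof}
 The surface $S$ is birational to a surface $S_0\subset\PP^3$. Choose a smooth threefold
 $V'\subset V$, a finite surjection $V'\to\PP^3$, and an integral surface $S_1\subset V'$ mapping
 onto $S_0$. By Abhyankar's embedded resolution of surfaces in smooth threefolds, which holds in
 every characteristic \cite[Theorem 1.2]{Cut}, there is a sequence of blow-ups of points and smooth
 curves in $V'$ after which the strict transform $S_2$ of $S_1$ is smooth. Blow up $V$ along the
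 same centers and then along $S_2$, and let $E_1$ be the inverse image of $S_2$.
 (For $n=3$ the last blow-up is trivial and $E_1=S_2$.)
 The dominant rational map $S_2\dashrightarrow S$ is a morphism, since $S_2$ is smooth and
 $S\subset A^2\times C^5$ embeds in an abelian variety. Thus $E_1$ maps onto $S$.
\end{proof}

The second step makes the divisor contractible; compare Schr\"oer \cite[Proposition 1.6]{Sch}.

\begin{lem}\label{lem:contract}
 There is a blow-up $\sigma\colon X\to V_1$ along a smooth divisor of $E_1$ such that the strict
 transform $E\cong E_1$ is the fiber $g_X^{-1}(o)$ of a morphism $g_X\colon X\to\PP^N$ which is finite
 over $\PP^N\setminus\{o\}$.
\end{lem}

\begin{proof}
 Take a divisor $L$ on $V_1$ such that $L$ and $L+E_1$ are very ample, and a smooth member
 $G\in|L+E_1|$ transversal to $E_1$. Let $\sigma$ be the blow-up along $G\cap E_1$. The strict
 transform $G'$ of $G$ is disjoint from $E$ and linearly equivalent to $E+\sigma^*L$. The linear
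 system spanned by $G'$ and $E+\sigma^*|L|$ is therefore free. It defines a morphism $g_X$ for which
 $E$ is the fiber over a point $o$.

 On $X\setminus E$, the composite of $g_X$ with the projection from $o$ is $\sigma$ followed by the
 embedding $|L|$. So every other fiber of $g_X$ is a closed subset of a fiber of $\sigma$ that does
 not meet $E$. The positive-dimensional fibers of $\sigma$ are lines which meet $E$.
 Hence the other fibers of $g_X$ are finite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
 Let $X$ and $E$ be as in Lemma \ref{lem:contract}. The constructions of $S$, $X$ and $E$ are
 compatible with base change along $k\hookrightarrow k'$, so we may assume that $k'=k$.

 We first observe that there is no proper flat $\OO$-scheme $\Y'$, with special fiber $Y'$ of pure
 dimension at least $3$, and finite morphism $f'\colon Y'_\red\to X$ such that
 \begin{equation*}
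  \text{$W=f'^{-1}(E)$ is nowhere dense in $Y'$ and maps onto $S$.}\tag{$*$}
 \end{equation*}
 Indeed, $f'^*E$ would be an effective Cartier divisor on $Y'_\red$, and $g_X\circ f'$ would satisfy
 Assumption \ref{assump:contr}. The reduced union of the $\D_j$ in Theorem \ref{thm:stability} would
 then be proper and flat with reduced special fiber $W$, contrary to
 Proposition \ref{prop:surface}.

 We prove (i). Suppose that $f$ is finite. Let $\Y'$ be a reduced irreducible component of $\Y$ of
 maximal dimension. It is flat, and $Y'$ has pure dimension $n$. Each component of $Y'$ maps
 onto $X$, so $(*)$ holds. This is a contradiction.

 Next we prove (ii). Put $m=\dim Y$, and suppose that all fibers of $f$ have dimension at most $m-3$.
 Replacing $\Y$ by a component of maximal dimension, we may assume that $\Y$ is integral. Then $Y$
 has pure dimension $m$, and $f^{-1}(E)$ has pure dimension $m-1$. Fix a projective embedding
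 of $\Y$ and an integer $d\ge n$.

 We use a standard dimension count (cf.\ \cite[Lemma 3.1]{KV}). Let $Z\subset Y$ be a closed subset
 whose fibers $Z_x$ over $X$ have dimension at most $r$, where $r\ge 1$. Containing a given
 irreducible subvariety of positive dimension imposes at least $d+1$ conditions on a hypersurface
 $G$ of degree $d$. So the closed set of pairs $(x,G)$ with $\dim(Z_x\cap G)=r$ has dimension at most
 $n+\dim|\OO(d)|-d-1$, and does not dominate $|\OO(d)|$. For general $G$, all fibers of $Z\cap G$ over
 $X$ thus have dimension at most $r-1$.

 Applying this $m-3$ times, we find hypersurfaces $G_1,\ldots,G_{m-3}$ whose intersection with $Y$ has
 dimension $3$ and is finite over $X$, and whose intersection with $f^{-1}(E)$ has dimension $2$.
 Lift their equations to $\OO$, and let $\Y'$ be the reduced intersection of $\Y$ with the lifted
 hypersurfaces. Each component of $\Y'$ has dimension at least $4$. Hence $\Y'$ is flat and $Y'$ has
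 pure dimension $3$. The fibers of the surjection $f^{-1}(E)\to S$ have dimension at least $m-3$,
 so each of them meets $G_1\cap\cdots\cap G_{m-3}$. Therefore $(*)$ holds, which is again a
 contradiction.
\end{proof}

\begin{cor}\label{cor:homeo}
 The variety $X$ has the properties (i), (ii) and (iii) of Theorem \ref{thm:intro-main}.
\end{cor}

\begin{proof}
 Property (i) is contained in Theorem \ref{thm:main} (i).

 For (ii), suppose that $Y$ is proper over $k$ and $Y^{\mathrm{perf}}\cong X^{\mathrm{perf}}$ over $k$.
 As $X$ is of finite type, the morphism $Y^{\mathrm{perf}}\to X$ factors through a finite stage of the
 Frobenius tower of $Y_\red$. This gives a $k$-morphism $Y_\red\to X^{(q)}$, for some power $q$ of $p$,
 which is proper and bijective, hence finite. Now $X^{(q)}$ is the base change of $X$ along an
 embedding $k\hookrightarrow k$. So Theorem \ref{thm:main} (i) shows that $Y$ does not lift.

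 For (iii), suppose that an effective cycle on $\PP^N_K$ specializes to a positive multiple of $[X]$.
 The reduced closure of its support in $\PP^N_\OO$ is flat, with reduced special fiber $X$.
 This contradicts Theorem \ref{thm:main} (i) for $f=\mathrm{id}$.
\end{proof}

Taking $V=\PP^3$, we obtain the rational threefold announced in the introduction.

\appendix
\section{One-forms with vanishing cup product}\label{sec:forms}
Let $Z$ be a connected compact K\"ahler surface. We write the harmonic representative of a class
$\alpha\in H^1(Z,\C)$ as $\alpha'+\overline{\alpha''}$, where $\alpha'$ and $\alpha''$ are holomorphic.
The following lemma is the elementary part of Catanese's isotropic subspace theorem \cite{Cat}.
We include a proof, since we need it for classes which are not real.

\begin{lem}\label{lem:forms}
 Let $\alpha,\beta\in H^1(Z,\C)$ be linearly independent classes with $\alpha\cup\beta=0$.
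 Then at every point of $Z$, the forms $\alpha'$, $\alpha''$, $\beta'$, $\beta''$ span a space of
 dimension at most $1$.
\end{lem}

\begin{proof}
 The components of $\alpha\cup\beta$ of types $(2,0)$ and $(0,2)$ vanish. As holomorphic two-forms
 inject into cohomology, we have $\alpha'\wedge\beta'=\alpha''\wedge\beta''=0$. This proves the lemma
 if $\alpha'=\beta'=0$ or $\alpha''=\beta''=0$, so we exclude these cases.

 Near each point of a dense open subset we can then write
 \[
  \alpha'=a\theta,\quad\beta'=b\theta,\quad\alpha''=c\eta,\quad\beta''=d\eta,
 \]
 with holomorphic one-forms $\theta,\eta$ and nowhere vanishing pairs $(a,b)$, $(c,d)$ of holomorphic
 functions. The exact form $\gamma=\alpha\wedge\beta$ equals $(a\bar d-b\bar c)\,\theta\wedge\bar\eta$
 there, and so
 \[
  \gamma\wedge\bar\gamma=-|a\bar d-b\bar c|^2\,(\theta\wedge\eta)\wedge\overline{(\theta\wedge\eta)}.
 \]
 Thus $\gamma\wedge\bar\gamma$ is everywhere non-positive. Its integral is zero, hence it vanishes.

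 Suppose that $\theta\wedge\eta$ has no zero on some connected non-empty open set. On this set the
 holomorphic map $[a:b]$ to $\PP^1$ equals the antiholomorphic map $[\bar c:\bar d]$, so both are a
 constant $[s:t]$. Then $t\alpha-s\beta$ vanishes on an open set, hence on $Z$, contrary to the linear
 independence of $\alpha$ and $\beta$. Therefore $\theta\wedge\eta=0$, and the lemma follows by
 continuity.
\end{proof}

\end{document}
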